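# Min-max harmonic spheres in spaces with curvature bounded above

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact locally CAT(κ) space with a non-trivial homotopy group $\pi_k$, $k\ge2$, contains a non-constant harmonic 2-sphere. More generally, the width of every homotopy class of sweepouts is the energy of a harmonic map plus the energies of finitely many harmonic spheres. The proof uses only a local semiconvexity property of the target, which reversible Finsler manifolds also have. This answers a question of Meier, Vikman and Wenger. We also show that the hypotheses under which they treated $k=2$ do not suffice for any $k\ge3$.

## 1. Introduction

Throughout, $E$ is the Korevaar–Schoen energy [KS], equal to $\int|\nabla u|^2$ for Riemannian targets. A continuous Sobolev map from a surface to a metric space $X$ is *harmonic* if every point is the centre of a disc on which the map minimizes $E$ among all $W^{1,2}$ maps to $X$ with the same trace.

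### Previous results

Sacks and Uhlenbeck [SU] proved that a closed Riemannian manifold with $\pi_k\ne0$ for some $k\ge2$ contains a non-constant harmonic sphere. Jost [J] proved that min-max values of the energy are sums of energies of harmonic maps; see also Colding–Minicozzi [CM] and Lamm [La]. For singular targets the following is known.

- Breiner, Fraser, Huang, Mese, Sargent and Zhang [B1] proved a dichotomy for compact locally CAT(1) spaces. Either a given map from a closed surface is homotopic to a harmonic map, or there is a harmonic sphere.
- Breiner and Lakzian [BL] proved bubble tree convergence for sequences of harmonic maps into such spaces.
- Lin [Li] carried out a min-max construction of closed geodesics in such spaces.
- Meier, Vikman and Wenger [MVW] found a non-constant harmonic sphere whenever $\pi_2(X)\neq0$. They assume that $X$ is compact and quasiconvex, admits a local quadratic isoperimetric inequality, and that all 2-spheres of small diameter in $X$ are null-homotopic.

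None of these results guarantees a harmonic sphere when $\pi_2(X)=0$. The authors of [MVW] state that they do not know whether the Sacks–Uhlenbeck theorem holds in their setting, and ask:

> Let $X$ be a compact metric space with non-trivial $k$-th homotopy group for some $k\ge2$. Under what additional conditions does $X$ admit a non-trivial harmonic 2-sphere?

### New results

**Theorem A.** *Let $X$ be a compact locally CAT(κ) space, or a closed manifold with a smooth, strongly convex, reversible Finsler metric. If $\pi_k(X)\ne0$ for some $k\ge2$, then there is a non-constant harmonic map $S^2\to X$. In the CAT(κ) case it is Lipschitz and weakly conformal.*

Both classes of spaces have the following property.

**Definition.** A compact metric space $X$ is *semiconvex* if there are constants $r_0,c\in(0,1]$ and $K\ge1$, and a Lipschitz map $(x,y,t)\mapsto m_t(x,y)\in X$, defined for $d(x,y)\le r_0$ and $t\in[0,1]$, with two properties. First,
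$$m_0(x,y)=x,\qquad m_1(x,y)=y,\qquad d(m_t(x,y),m_{t'}(x,y))\le K|t-t'|\,d(x,y).$$
Second, for fixed $x,y,t$ and $(x',y')\to(x,y)$,
$$d^2(m_t(x,y),m_t(x',y'))\le(1+Kt\ell^2)\big((1-t)a^2+tb^2\big)-c\,t(1-t)(\ell-\ell')^2+o(a^2+b^2).\tag{1}$$
Here $a=d(x,x')$, $b=d(y,y')$, $\ell=d(x,y)$ and $\ell'=d(x',y')$.

Let $\Sigma$ be a closed connected Riemannian surface, and give $C(\Sigma,X)$ the uniform metric $d_\infty$. Let $P$ be a finite simplicial complex and $P_0$ a possibly empty subcomplex. A *sweepout* is a continuous map $\sigma:P\to C(\Sigma,X)$ whose slices $\sigma_p$ are constant maps for $p\in P_0$. The *width* of a homotopy class $\Pi$ of sweepouts is
$$W(\Pi)=\inf_{\sigma\in\Pi}\sup_{p\in P}E(\sigma_p).$$
We call $\Pi$ *trivial* if it contains a sweepout all of whose slices are constant.

**Theorem B.** *Let $X$ be compact and semiconvex. For every $\Pi$ there are a harmonic map $u:\Sigma\to X$ and non-constant harmonic maps $\omega_1,\dots,\omega_n:S^2\to X$, with $n\ge0$, such that*
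$$W(\Pi)=E(u)+\sum_{i=1}^nE(\omega_i).$$
*If $\Pi$ is non-trivial, then $W(\Pi)>0$.*

Some condition beyond those of [MVW] is necessary.

**Theorem C.** *For every $k\ge3$ there is a compact quasiconvex metric space $X$ with a local quadratic isoperimetric inequality, with $\pi_2(X)=0$ and $\pi_k(X)\ne0$, such that every harmonic map $S^2\to X$ is constant.*

We do not decide the question for general Lipschitz manifolds or for spaces with only a lower curvature bound.

### Method

The key idea comes from [BL]: necks can be controlled without a PDE, using only local convexity of the target and the Hopf differential. In [BL] the Hopf differential is cancelled by a conformal suspension, and an isoperimetric inequality then bounds the energy of a neck by boundary terms.

Our approximating maps are not harmonic, so that suspension is unavailable. Lemma 4.2 is a neck inequality of the same kind in which the Hopf differential contributes an explicit error. It yields both removal of singularities and the energy identity.

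The approximating maps are critical points of the α-energy of [SU], in a metric sense inspired by [DM]. We make the error vanish by Struwe's monotonicity trick [St], as Lamm [La] did for smooth targets.

## 2. Preliminaries

By conformal invariance, we may assume that $\Sigma$ has constant curvature of absolute value at most $1/100$ and injectivity radius greater than $10$. We write $D(z,r)$ for geodesic discs and $A(a,b)$ for the annulus with radii $a<b$ about a given centre.

### Sobolev maps

We use the standard theory of metric-valued Sobolev maps [KS, HKST, LW]. This includes gluing along equal traces, absolute continuity on almost all lines, and the Poincaré and Morrey inequalities.

At almost every point, a Sobolev map $u$ has an approximate metric differential $s_u$, which is a seminorm on the tangent plane. Set
$$e(s)=\frac1\pi\int_{|\nu|=1}s(\nu)^2\,d\nu,\qquad e(u)=e(s_u),\qquad E(u)=\int e(u).$$
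We have $e(u)=e(v)$ almost everywhere on $\{u=v\}$.

The energy on every open set is lower semicontinuous under $L^2$ convergence [KS, Theorem 1.6.1]. So if $u_n\to u$ uniformly and $e(u_n)\rightharpoonup f$ in $L^\alpha$ with $\alpha>1$, then $e(u)\le f$. Hence $\int\Psi(e(u))$ is lower semicontinuous along such sequences for every convex increasing $\Psi\ge0$.

Let $X$ be semiconvex. Let $u,v$ be Sobolev maps with $\ell=d(u,v)\le r_0$, and let $\eta$ be a Sobolev function with values in $[0,1]$. Apply (1) at points of approximate differentiability, and then Minkowski's inequality on the unit circle. This gives
$$\sqrt{e(m_\eta(u,v))}\le\sqrt B+K\ell|\nabla\eta|,\tag{2}$$
where
$$B=(1+K\eta\ell^2)\big((1-\eta)e(u)+\eta e(v)\big)-c\,\eta(1-\eta)|\nabla\ell|^2\ \ge 0.$$

### Examples

**Proposition 2.1.** *The spaces in Theorem A are semiconvex.*

*Proof.* **The CAT(κ) case.** After scaling, all closed balls of some radius $4r_0\le1$ are CAT(1). The Euclidean cone over such a ball is CAT(0) [BH, II.3.14]. As in [B1], we interpolate in this cone.

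Let $z_t=(\rho,m_t(x,y))$ be the point at parameter $t$ on the segment from $(1,x)$ to $(1,y)$. This segment lies in the flat sector over the geodesic from $x$ to $y$, so $m_t(x,y)$ does not depend on the ball. With $\bar d=2\sin(d/2)$ we have
$$\rho^2=1-t(1-t)\bar d^2(x,y),\qquad |z_tz_t'|^2=(\rho-\rho')^2+\rho\rho'\,\bar d^2(m_t,m_t').$$
Since $\rho\ge1/2$, the Lipschitz conditions follow from convexity of the cone metric. The CAT(0) quadrilateral inequality [KS, §2.1] gives
$$|z_tz_t'|^2\le(1-t)a^2+tb^2-t(1-t)\big(\bar d(x,y)-\bar d(x',y')\big)^2 .$$
Finally, $(\rho\rho')^{-1}\le1+2t\ell^2+o(1)$ and $|\bar d(x,y)-\bar d(x',y')|\ge|\ell-\ell'|/2$. This proves (1).

**The Finsler case.** Let $F$ be the Finsler norm. Let $\gamma(t)=m_t(x,y)$ be the short geodesic of an auxiliary smooth Riemannian metric. The Lipschitz conditions are clear.

Work in one of finitely many charts, and put $\xi=x'-x$, $\zeta=y'-y$ and $N=|\xi|+|\zeta|$. Let $J$ be the Jacobi field along $\gamma$ with end values $\xi,\zeta$. The left side of (1) equals $\phi(t)+o(N^2)$, where $\phi=F^2(\gamma,J)$. The geodesic and Jacobi equations give
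$$|\gamma'|\le C\ell,\qquad|\gamma''|\le C\ell^2,\qquad|J''|\le C\ell|J'|+C\ell^2|J|.$$
For small $r_0$ it follows that $|J|\le CN$ and $J'=\zeta-\xi+O(\ell N)$.

The function $F^2$ is $C^{1,1}$, and it is 2-homogeneous and uniformly convex on the fibres. Therefore, for almost every $t$,
$$\phi''\ge c_1|J'|^2-C\ell|J||J'|-C\ell^2|J|^2\ge c_2|\zeta-\xi|^2-C\ell^2|\xi|^2 .$$
The last step uses $N\le2|\xi|+|\zeta-\xi|$ and the smallness of $r_0$.

Translation by $\xi$ changes lengths by a factor $1+O(|\xi|)$, so $|\ell-\ell'|\le C|\zeta-\xi|+C\ell|\xi|$. Thus $\phi''\ge2c(\ell-\ell')^2-C\ell^2a^2$. Integrating twice gives (1). ∎

From now until the end of Section 7, $X$ is compact and semiconvex.

### Lipschitz approximation

We use the following *patching* construction. Let $f:Y\to X$ be any map from a topological space. Let $(\varphi_i)$ be a locally finite sequence of continuous functions $Y\to[0,1]$. Assume that at most $N$ supports contain any given point, and that the interiors of the sets $\{\varphi_i=1\}$ cover $Y$. Given maps $f_i$ with $d(f_i,f)\le\delta$ on $\operatorname{supp}\varphi_i$, replace $f$ by $m_{\varphi_i}(f,f_i)$ successively for $i=1,2,\dots$.

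For small $\delta$ this is well defined, and all intermediate maps stay within $C_N\delta$ of $f$. This estimate is pointwise, so $\delta$ may depend on the point. Near an interior point of $\{\varphi_i=1\}$, the result is obtained from $f_i$ by fewer than $N$ interpolations with other $f_j$. In particular, its regularity does not depend on that of $f$.

**Lemma 2.2.**

(a) *Every continuous map $\Sigma\to X$ is a uniform limit of Lipschitz maps.*

(b) *For $v\in W^{1,2}(\Sigma,X)$ there are Lipschitz maps $v_n$ with $e(v_n)\to e(v)$ in $L^1$, such that $v_n\to v$ locally uniformly on every open set where $v$ is continuous.*

(c) *$W(\Pi)$ is finite, and it can be computed using only sweepouts with uniformly Lipschitz slices.*

*Proof.* (a) Patch the map with constants, using a cover by small discs with bounded overlap.

(b) Outside a null set we have $d(v(x),v(y))\le C|x-y|(g(x)+g(y))$, where $g\in L^2$ is the maximal function of $\sqrt{e(v)}$. Hence there are compact sets $Z_\lambda$ on which $v$ is $\lambda$-Lipschitz, with $\lambda^2|\Sigma\setminus Z_\lambda|\to0$ as $\lambda\to\infty$. Put $\varrho=\operatorname{dist}(\cdot,Z_\lambda)$. Then $\lambda\varrho\to0$ uniformly.

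Let $f(z)$ be the value of $v$ at a point of $Z_\lambda$ nearest to $z$. Take a Whitney cover of $\Sigma\setminus Z_\lambda$ with centres $z_i$ and cutoffs satisfying $|\nabla\varphi_i|\le C/\varrho(z_i)$. Patch $f$ on this open set with the constants $f(z_i)$; here $\delta=C\lambda\varrho$.

The result $v_\lambda$ equals $v$ on $Z_\lambda$, satisfies $d(v_\lambda,f)\le C\lambda\varrho$, and is locally $C\lambda$-Lipschitz off $Z_\lambda$. So it is $C\lambda$-Lipschitz on $\Sigma$. Both convergence statements follow.

(c) Let $\sigma\in\Pi$ have $\sup_pE(\sigma_p)=M\le\infty$. Cover $P$ by finitely many open sets $U_i$, with multiplicity at most $\dim P+1$, on each of which $\sigma$ varies by less than $\delta$. Choose $p_i\in U_i$, taking $p_i\in P_0$ when possible.

By (a) or (b) there is a Lipschitz map $v_i$ within $\delta$ of $\sigma_{p_i}$, with $E(v_i)\le M+\delta$. Take $v_i=\sigma_{p_i}$ if $p_i\in P_0$. Patch $\sigma$ with the $v_i$, using cutoffs that depend only on $p$ and are supported in the $U_i$.

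The result is a sweepout with uniformly Lipschitz slices. By (2), their energies are at most $(1+C\delta^2)(M+\delta)$. The new sweepout is $C\delta$-close to $\sigma$, so $m_t$ gives a homotopy between the two. ∎

## 3. Critical points of the α-energy

For $1<\alpha\le3/2$, put $\beta=\alpha-1$ and
$$F_\alpha(u)=\int_\Sigma(1+e(u))^\alpha,\qquad H_\alpha(u)=\int_\Sigma(1+e(u))^\alpha\log(1+e(u)).$$
Both are defined to be $+\infty$ on $C(\Sigma,X)\setminus W^{1,2\alpha}$. By Morrey's inequality and lower semicontinuity, the sublevel sets of $F_\alpha$ are compact in $C(\Sigma,X)$, and $H_\alpha$ is lower semicontinuous on them.

Call $u$ *α-critical* if $F_\alpha(u)<\infty$ and
$$F_\alpha(v)\ge F_\alpha(u)-o(d_\infty(u,v))\quad\text{as }v\to u.$$
For such a map we write
$$e=e(u),\qquad w=(1+e)^\beta,\qquad d\mu=(1+e)^\alpha\,dA .$$
We will use the elementary inequalities
$$(1+e)^\alpha\le2we+2,\qquad 1\le w\le1+\beta(1+e)^\alpha.\tag{3}$$
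**In Sections 3 and 4, all constants are independent of $\alpha$ and $u$.**

**Lemma 3.1.** *There is $\delta_0\in(0,r_0)$ such that every α-critical map $u$ has the following properties.*

(a) *If $\varphi\in W^{1,2\alpha}(\Sigma)$, $Q\in X$, and $d(u,Q)\le\delta_0$ on $\operatorname{supp}\varphi$, then*
$$\int w\varphi^2e\le64K^2\int w\,d^2(u,Q)|\nabla\varphi|^2.$$

(b) *For every $v\in W^{1,2\alpha}(\Sigma,X)$,*
$$F_\alpha(u)\le F_\alpha(v)+C\int d^2(u,v)\,d\mu.$$

(c) *Let $V$ be open with $\operatorname{diam}u(V)\le\delta_0$, and let $v\in W^{1,2\alpha}(\Sigma,X)$ equal $u$ outside $V$. Then $\int we\le\int w\,e(v)$ and $F_\alpha(u)\le F_\alpha(v)$.*

*Proof.* Let $v\in W^{1,2\alpha}(\Sigma,X)$ and $\ell=d(u,v)$. Let $0\le\eta\in W^{1,2\alpha}(\Sigma)$ have support in $\{\ell<r_0\}$. For small $t>0$ put $u_t=m_{t\eta}(u,v)$, extended by $u$ off the support of $\eta$. Then $d_\infty(u,u_t)=O(t)$.

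Squaring (2) gives $e(u_t)\le e+tg_t$, where $g_t$ converges pointwise as $t\to0$ and is dominated in $L^\alpha$. Criticality gives $\int wg_0\ge0$, that is,
$$0\le\int w\Big\{\eta\big[e(v)-e+K\ell^2e-c|\nabla\ell|^2\big]+2K\ell|\nabla\eta|\sqrt e\Big\}.\tag{4}$$
For (a), require $K\delta_0^2\le1/2$, take $v\equiv Q$ and $\eta=\varphi^2$, and use the Cauchy–Schwarz inequality.

Now let $v$ be arbitrary. Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,r_0/4]$ and to $0$ on $[r_0/2,\infty)$. Put $G(\ell)=\int_0^\ell\zeta$ and take $\eta=\zeta(\ell)^2$. Then
$$2K\ell|\nabla\eta|\sqrt e\le\tfrac c2\zeta^2|\nabla\ell|^2+\tfrac{8K^2}{c}\ell^2\zeta'^2e .$$
Considering the cases $\ell\le r_0/4$ and $\ell\ge r_0/4$ separately, we also have
$$1-\zeta^2+K\ell^2\zeta^2+\tfrac{8K^2}c\ell^2\zeta'^2\le C_1G(\ell)^2.$$
Thus (4) yields
$$\int we+\frac c2\int w|\nabla G(\ell)|^2\le\int w\,e(v)+C_1\int wG(\ell)^2e.\tag{5}$$
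By convexity, $F_\alpha(v)-F_\alpha(u)\ge\alpha\int w(e(v)-e)$. Since $G(\ell)\le\ell$, this proves (b).

For (c), apply (a) with $\varphi=G(\ell)$ and $Q\in u(V)$. If $64K^2C_1\delta_0^2\le c/2$, the last term of (5) is absorbed by the gradient term on the left. ∎

This use of a Hardy-type inequality parallels the proof of energy convexity in [CM].

Part (c) lets us vary the domain. For a seminorm $s$ and an invertible linear map $L$, polar coordinates give
$$e(s\circ L)=\frac1{\pi|\det L|}\int_{|\nu|=1}s(\nu)^2|L^{-1}\nu|^{-4}\,d\nu .$$
This is smooth in $L$. Its derivative at the identity in the direction $\dot L$ is $e(s)\operatorname{tr}\dot L+\langle\mathcal T(s),\dot L\rangle$, where
$$\mathcal T(s)=\frac1\pi\int_{|\nu|=1}s(\nu)^2(4\,\nu\otimes\nu-2\,\mathrm{Id})\,d\nu .$$
The trace-free tensor $\mathcal T(s_u)$ plays the role of the Hopf differential.

Compose $u$ with the flow of a smooth vector field $\xi$ of small support, change variables, and use (c). We obtain
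$$\int\alpha w\langle\mathcal T(s_u),\nabla\xi\rangle+w(\beta e-1)\operatorname{div}\xi=0.\tag{6}$$
This identity is linear in $\xi$. By a partition of unity and mollification, it holds for all Lipschitz vector fields.

## 4. Small energy estimates

**Lemma 4.1.** *There are $\varepsilon_0,\gamma>0$ with the following property. If $u$ is α-critical, $R\le1$ and $\mu(D(z,R))\le\varepsilon_0$, then*
$$d(u(x),u(y))\le C\mu(D(z,R))^{1/2}\,(|x-y|/R)^\gamma\qquad\text{for }x,y\in D(z,R/8).$$

*Proof.* First suppose that $\operatorname{diam}u(D(x,\rho))\le\delta_0$ for some disc with $\rho\le1$. Let $D(y,2r)\subset D(x,\rho)$ and $A=D(y,2r)\setminus D(y,r)$. By the Poincaré inequality there is $Q\in u(A)$ with
$$\int_A(d(u,Q)/r)^{2\alpha}\le C\mu(A).$$
Lemma 3.1(a) and Young's inequality give
$$\int_{D(y,r)}we\le C\int_Aw\,(d(u,Q)/r)^2\le C\mu(A).$$
By (3) and $r^2\le C\mu(A)$, we get $\mu(D(y,r))\le C\mu(A)$. Hence $\mu(D(y,r))\le\frac C{C+1}\mu(D(y,2r))$. Iterating and applying Morrey's Dirichlet growth theorem gives
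$$d(u(y),u(y'))\le C\mu(D(x,\rho))^{1/2}(|y-y'|/\rho)^\gamma\qquad\text{for }y,y'\in D(x,\rho/4).\tag{7}$$

It remains to remove the assumption on the diameter. Let $\varrho(x)=R-|x-z|$. Let $\tau$ be the largest number in $(0,1/2]$ such that
$$\operatorname{diam}u(D(x,\tau\varrho(x)))\le\delta_0\quad\text{for all }x\in D(z,R).$$
It exists because $u$ is uniformly continuous. By (7), the oscillation of $u$ on each disc $D(x,\tau\varrho(x)/4)$ is at most $C\sqrt{\varepsilon_0}$.

Put $\tau'=\min(2\tau,1/2)$. On $D(x,\tau'\varrho(x))$ we have $\varrho\ge\varrho(x)/2$. Dividing each radius of this disc into 17 equal steps, we see that the oscillation of $u$ on it is at most $34C\sqrt{\varepsilon_0}$. For small $\varepsilon_0$ this is at most $\delta_0$. By maximality $\tau=1/2$, so (7) applies to $D(z,R/2)$. ∎

Covering an annulus by boundedly many discs, we deduce for $r\le1$ that
$$\mu(A(r/2,4r))\le\varepsilon_0\ \Longrightarrow\ \operatorname{diam}u\big(\overline{A(r,2r)}\big)\le C\mu(A(r/2,4r))^{1/2}.\tag{8}$$

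**Lemma 4.2 (neck inequality).** *There is $\varepsilon_1\in(0,\varepsilon_0]$ with the following property. If $u$ is α-critical, $0<a<b\le1$ and $\mu(A(a/4,4b))\le\varepsilon_1$, then*
$$\mu(A(a,b))\le C\mu\big(A(a/2,a)\cup A(b,2b)\big)+C\beta F_\alpha(u)\Big(1+\log\frac ba\Big).$$

*Proof.* Write $A=A(a,b)$ and $T=A(a/2,a)\cup A(b,2b)$. In polar coordinates the metric is $dr^2+\operatorname{sn}(r)^2d\theta^2$. Let $\nu_\vartheta$ be the unit vector at angle $\vartheta$ from $\partial_r$, and put
$$q=s_u(\partial_r)^2,\qquad h=\frac2\pi\int_0^{2\pi}s_u(\nu_\vartheta)^2\cos2\vartheta\,d\vartheta.$$
In the orthonormal polar frame, the diagonal entries of $\mathcal T(s_u)$ are $h$ and $-h$.

*Step 1: a pointwise inequality.* For every seminorm $s$, the corresponding quantities satisfy
$$q\le e,\qquad e\le2h+C(e-q).\tag{9}$$
To see this, choose a linear form $\lambda$ with $|\lambda(\cdot)|\le s$ and $\lambda(\partial_r)=s(\partial_r)$. Then $e\ge|\lambda|^2\ge q$. If $e=q$, then $s=\sqrt q\,|dr|$, and so $h=e$. Hence $e-q$ has a positive minimum on the compact set of seminorms with $e=1$ and $h\le1/2$. Since $|h|\le2e$, homogeneity gives (9).

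*Step 2: comparison with radial maps.* For an angle $\theta_0$, define $v(r,\theta)=u(r,\theta_0)$. For almost every $\theta_0$, this map is $W^{1,2\alpha}$ on $A(a/4,4b)$ and $e(v)(r,\theta)=q(r,\theta_0)$.

Put $\ell=d(u,v)$. By (8), if $\varepsilon_1$ is small, then $\ell\le C\sqrt{\varepsilon_1}<r_0$ on the closure of $A(a/2,2b)$. Integrating around circles, we also have, for almost every $r$,
$$(\ell/r)^{2\alpha}\le C\int_0^{2\pi}e(r,\theta')^\alpha\,d\theta'.\tag{10}$$

Let $\eta(r)$ be a cutoff equal to $1$ on $[a,b]$ and supported in $[a/2,2b]$, with $|\eta'|\le C/r$. Apply Lemma 3.1(b) to $\hat v=m_\eta(u,v)$ and average over $\theta_0$.

On $A$, the average of $\int(1+e(\hat v))^\alpha$ is exactly $\int_A(1+q)^\alpha$. On $T$, inequality (2) gives $e(\hat v)\le C(e+e(v)+\ell^2/r^2)$, so by (10) the average there is at most $C\mu(T)$. Elsewhere $\hat v=u$. Since $(1+q)^\alpha\le w(1+q)$, we conclude that
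$$\int_Aw(e-q)\le\int_A\big[(1+e)^\alpha-(1+q)^\alpha\big]\le C\mu(T)+C\varepsilon_1\mu(A).\tag{11}$$

*Step 3: the Hopf term.* Put $f(r)=\int_{\max(r,a)}^bd\rho/\operatorname{sn}(\rho)$ for $r\le b$, and $f=0$ for $r\ge b$. Take $\xi=f\operatorname{sn}(r)\,\partial_r$ in (6). In the polar frame,
$$\nabla\xi=\operatorname{diag}(f\operatorname{sn}'-\mathbf 1_A,\ f\operatorname{sn}').$$
Hence
$$\alpha\int_Awh=\int_{\{r<b\}}w(\beta e-1)\operatorname{div}\xi .$$
We have $|\operatorname{div}\xi|\le C\big(1+\log(b/\max(r,a))\big)$. By (3), $|w(\beta e-1)|\le1+2\beta(1+e)^\alpha$. Therefore
$$\Big|\int_Awh\Big|\le Cb^2+C\beta F_\alpha(u)\Big(1+\log\frac ba\Big).\tag{12}$$

By (3), $\mu(A)\le2\int_Awe+Cb^2$, and clearly $b^2\le C\mu(T)$. Combine this with (9), (11) and (12). For small $\varepsilon_1$, the term $C\varepsilon_1\mu(A)$ is absorbed on the left. ∎

## 5. Min-max critical points

Fix $\Pi$, write $W=W(\Pi)$, and put
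$$W_\alpha=\inf_{\sigma\in\Pi}\sup_pF_\alpha(\sigma_p).$$
This is nondecreasing in $\alpha$ and at least $W+|\Sigma|$. By Lemma 2.2(c), it is finite and tends to $W+|\Sigma|$ as $\alpha\to1$.

**Proposition 5.1.** *Suppose that $\alpha\in(1,3/2)$ and that the derivative $W'_\alpha$ with respect to $\alpha$ exists. Then there is an α-critical map $u$ with $F_\alpha(u)=W_\alpha$ and $H_\alpha(u)\le W_\alpha'+2$.*

*Proof.* If $W_\alpha=|\Sigma|$, take a constant map. Otherwise suppose that no such $u$ exists. Write $F=F_\alpha$, and consider the compact set
$$Z=\{F\le W_\alpha,\ H_\alpha\le W'_\alpha+2\}.$$

*Almost maximal slices approach $Z$.* Take $\lambda_n\downarrow0$. For large $n$, choose $\sigma^n\in\Pi$ with
$$\sup_pF_{\alpha+\lambda_n}(\sigma^n_p)\le W_\alpha+(W'_\alpha+1)\lambda_n.$$
Call a slice of $\sigma^n$ *high* if $F\ge W_\alpha-\lambda_n$ on it. Since $H_\alpha\le(F_{\alpha+\lambda_n}-F_\alpha)/\lambda_n$, high slices satisfy $H_\alpha\le W'_\alpha+2$. By compactness and lower semicontinuity, any neighbourhood of $Z$ contains all high slices of $\sigma^n$ for large $n$.

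*A deformation near $Z$.* By (2) and convexity, there is a constant $C_2$ such that
$$F(m_t(u,v))\le(1-t)F(u)+t\big(F(v)+C_2d_\infty^2(u,v)\big)\tag{13}$$
whenever $F(u),F(v)\le W_\alpha+1$ and $d_\infty(u,v)\le r_0$.

For each $u\in Z$ there is a map $v$ with
$$d_\infty(u,v)<r_0,\qquad F(v)+C_2d^2_\infty(u,v)<W_\alpha.$$
Indeed, if $F(u)<W_\alpha$ we take $v=u$, and otherwise we use that $u$ is not critical.

Hence $Z$ is covered by finitely many balls $B(u_i,\rho_i)$, $1\le i\le N$, for which there are maps $v_i$ and a number $\delta>0$ with
$$d_\infty(u,v_i)<r_0,\qquad F(v_i)+C_2d_\infty^2(u,v_i)\le W_\alpha-\delta\qquad\text{for }u\in B(u_i,3\rho_i).$$
If $u_i$ is constant, then $v_i=u_i$. If it is not, we choose $\rho_i$ so small that $B(u_i,3\rho_i)$ contains no constant map.

Let $\chi_i:C(\Sigma,X)\to[0,1]$ be continuous, equal to $1$ on $B(u_i,2\rho_i)$, and supported in $B(u_i,3\rho_i)$. Fix $\tau\in(0,1)$ with $NK\tau r_0<\min_i\rho_i$. Define
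$$\Theta_i(u)=m_{\tau\chi_i(u)}(u,v_i),$$
with $\Theta_i(u)=u$ off the support of $\chi_i$. Each $\Theta_i$ is continuous and sends constant maps to constant maps. Letting $\tau$ decrease to $0$ shows that it preserves $\Pi$. If $F(u)\le W_\alpha+1$, then (13) gives
$$F(\Theta_iu)\le(1-t)F(u)+t(W_\alpha-\delta),\qquad t=\tau\chi_i(u).$$
In particular, $F(\Theta_iu)\le\max(F(u),W_\alpha-\delta)$.

Apply $\Theta_N\circ\dots\circ\Theta_1$ to $\sigma^n$ for large $n$. A slice that is not high ends with $F\le W_\alpha-\min(\lambda_n,\delta)$. A high slice starts in some $B(u_i,\rho_i)$, and it is still in $B(u_i,2\rho_i)$ when $\Theta_i$ is applied. So it ends with
$$F\le W_\alpha+(1-\tau)(W'_\alpha+1)\lambda_n-\tau\delta.$$
For large $n$, these two bounds contradict the definition of $W_\alpha$. ∎

The function $W'_\alpha$ is integrable near $\alpha=1$, while $1/(\alpha-1)$ is not. So there are $\alpha_j=1+\beta_j\to1$ with $\beta_jW'_{\alpha_j}\to0$. Proposition 5.1 gives $\alpha_j$-critical maps $u_j$ with
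$$F_{\alpha_j}(u_j)=W_{\alpha_j}\to W+|\Sigma|,\qquad\beta_jH_{\alpha_j}(u_j)\to0.\tag{14}$$
Let $w_j$ and $\mu_j$ be their weights and measures, and let $\Lambda=\sup_j\mu_j(\Sigma)$. We pass to subsequences freely.

## 6. Limits and rescaled limits

We treat two cases together.

**Case I.** Put $\Omega=\hat\Omega=\Sigma$, $\psi_j=\mathrm{id}$, $r_j=1$ and $\iota=1$.

**Case II.** Put $\Omega=\mathbb C$, $\hat\Omega=\mathbb C\cup\{\infty\}=S^2$ and $\iota=0$. We are given points $y_j\in\Sigma$ and radii $r_j\to0$ with
$$\beta_j\log(1/r_j)\to0.\tag{15}$$
Let $\psi_j(z)$ be the point with coordinate $r_jz$ in the standard conformal chart centred at $y_j$. We normalize the chart so that $r_j^{-2}\psi_j^*g$ converges smoothly to the Euclidean metric on compact sets, where $g$ is the metric of $\Sigma$.

A tilde denotes pull-back by $\psi_j$.

**Proposition 6.1.** *Along a subsequence, there are a finite set $S\subset\Omega$, masses $M_z\ge\varepsilon_0$ for $z\in S$, and a harmonic map $\omega:\hat\Omega\to X$ such that $\tilde u_j\to\omega$ locally uniformly on $\Omega\setminus S$ and*
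$$\tilde\mu_j\rightharpoonup\mu_\infty=(\iota+e(\omega))\,dA+\sum_{z\in S}M_z\delta_z\quad\text{on }\Omega.$$

*Proof.* *Step 1: convergence.* Let $\mu_\infty$ be a weak limit of $\tilde\mu_j$, and put $S=\{z:\mu_\infty(\{z\})\ge\varepsilon_0\}$. By Lemma 4.1 and the Arzelà–Ascoli theorem, a subsequence of $\tilde u_j$ converges locally uniformly off $S$ to a map $\omega$ of finite energy. Put $\hat S=S\cup(\hat\Omega\setminus\Omega)$. Points have zero capacity, so $\omega\in W^{1,2}(\hat\Omega,X)$.

By Jensen's inequality, the mean of $\tilde w_j$ over any fixed disc is at most $(C\Lambda r_j^{-2})^{\beta_j}$, which tends to $1$. Since $\tilde w_j\ge1$, it follows that $\tilde w_j\to1$ in $L^1_{\rm loc}(\Omega)$.

*Step 2: a comparison inequality.* Suppose that:

- $V\subset\hat\Omega$ is open and $\operatorname{diam}\omega(V\setminus\hat S)<\delta_0$;
- $\eta$ is Lipschitz, takes values in $[0,1]$, and has compact support in $V\setminus\hat S$;
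- $v:\hat\Omega\to X$ is Lipschitz, and $d(v,\omega)<\delta<r_0$ on the closure of $\{0<\eta<1\}$.

For large $j$, define a map $v_j$ to be $\tilde u_j$ where $\eta=0$, $v$ where $\eta=1$, and $m_\eta(\tilde u_j,v)$ elsewhere. It is locally $W^{1,2\alpha_j}$, and (2) gives
$$e(v_j)\le(1+C\delta)\big((1-\eta)e(\tilde u_j)+\eta e(v)\big)+C\delta|\nabla\eta|^2.$$
The weighted inequality in Lemma 3.1(c) is conformally invariant, and for large $j$ it applies on the set $\{\eta>0\}$. Since $e(v)$ and $|\nabla\eta|$ are bounded and $\tilde w_j\to1$ in $L^1_{\rm loc}$, we obtain
$$\limsup_j\int\eta\tilde w_je(\tilde u_j)\le(1+C\delta)\int\eta\,e(v)+C\delta\Big(\Lambda+\int|\nabla\eta|^2\Big).\tag{16}$$
On the other hand, lower semicontinuity gives
$$\int\eta\,e(\omega)\le\liminf_j\int\eta\tilde w_je(\tilde u_j).\tag{17}$$

Let $v$ run through the approximations of $\omega$ from Lemma 2.2(b), and then let $\delta\to0$. Together with a partition of unity, (16) and (17) show that
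$$\tilde w_je(\tilde u_j)\,dA\rightharpoonup e(\omega)\,dA\quad\text{on }\Omega\setminus S.$$
The remaining part of $\tilde\mu_j$ is $\tilde w_j\,\psi_j^*dA$, which converges to $\iota\,dA$. This proves the formula for $\mu_\infty$.

*Step 3: continuity at $\hat S$.* Let $z\in S$, and let $0<a<b$ with $b$ so small that $\mu_\infty(D(z,5b)\setminus\{z\})<\varepsilon_1$. Apply Lemma 4.2 to $u_j$ with centre $\psi_j(z)$ and radii $ar_j$ and $br_j$. Let $j\to\infty$, so that the error term vanishes, and then let $a\to0$. We get
$$\mu_\infty(D(z,b)\setminus\{z\})\le C\mu_\infty(A(b,2b)).$$
Hole filling shows that the left side is $O(b^{\gamma'})$ for some $\gamma'>0$. Passing to the limit in (8) gives
$$\operatorname{diam}\omega\big(\overline{A(b,2b)}\big)=O(b^{\gamma'/2}).$$
This is summable over dyadic values of $b$, so $\omega$ extends continuously to $z$.

At $\infty$ in Case II, use the centre $y_j$, take $a$ large, and let first $j\to\infty$ and then $b\to\infty$. This gives $\mu_\infty(\{|z|>a\})\le C\mu_\infty(A(a/2,a))$, and the same argument applies.

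*Step 4: minimality.* Let $z\in\hat\Omega$. Choose discs $D\Subset V$ centred at $z$ with $V\cap\hat S\subset\{z\}$ and $\operatorname{diam}\omega(V)<\delta_0$. Let $v\in W^{1,2}(D,X)$ have the same trace as $\omega$, and extend it by $\omega$ to $\hat\Omega$. Choose a cutoff $\eta_0\in C_c^\infty(V)$ equal to $1$ near $\bar D$.

The Lipschitz approximations $v_n$ of $v$ from Lemma 2.2(b) converge uniformly to $\omega$ on the closure of $\{0<\eta_0<1\}$. We may also arrange that $v_n\equiv\omega(z)$ near $z$, at an energy cost of at most $1/n$.

To do so, first precompose $v_n$ with a radial map that collapses a tiny disc $D(z,\epsilon)$ to $z$ and is the identity outside $D(z,2\epsilon)$. This costs $O(\epsilon^2\operatorname{Lip}(v_n)^2)$. Next join $v_n(z)$ to $\omega(z)$ by a Lipschitz path: follow $v_n$ to a point of $V$ where it is close to $\omega$, and then use $m_t$ twice. Insert this path in $D(z,\epsilon)$ by composing it with a logarithmic cutoff of arbitrarily small Dirichlet integral.

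Let $\eta_\rho$ vanish on $D(z,\rho)$, equal $1$ outside $D(z,2\rho)$, and satisfy $\int|\nabla\eta_\rho|^2\le C$. Fix $\delta$. For large $n$ and then small $\rho$, continuity of $\omega$ at $z$ allows us to apply (16) and (17) to $v_n$ and $\eta=\eta_0\eta_\rho$. Let $\rho\to0$, then $n\to\infty$, then $\delta\to0$. We obtain
$$\int\eta_0\,e(\omega)\le\int\eta_0\,e(v).$$
Thus $\omega$ minimizes energy on $D$. ∎

## 7. Proofs of Theorems A and B

Call a number $M\ge\varepsilon_0$ a *concentrated mass* if, along a subsequence, there are points $z_j\in\Sigma$ and radii $R_j\to0$ with
$$\mu_j(D(z_j,LR_j))\to M\quad\text{for every }L>0.$$
Each mass $M_z$ in Proposition 6.1 is a concentrated mass. To see this, take $z_j=\psi_j(z)$ and $R_j=t_jr_j$, where $t_j\to0$ sufficiently slowly.

**Lemma 7.1.** *Every concentrated mass is a finite sum of energies of harmonic spheres.*

*Proof.* Put $\varepsilon=\varepsilon_1/2$. As in [P] and [BL], we choose the bubble scale so that a fixed small amount of energy remains outside it. Let $D(y_j,r_j)$ be a disc of least radius with
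$$\mu_j\big(D(y_j,r_j)\cap D(z_j,R_j)\big)\ge M-\varepsilon.$$
For each fixed $L\in(0,1)$ and large $j$, the disc $D(z_j,LR_j)$ is a competitor, and it meets $D(y_j,r_j)$. So $r_j/R_j\to0$ and $|y_j-z_j|/R_j\to0$. It follows that $\mu_j(D(y_j,LR_j))\to M$ for every $L>0$.

The part of $D(y_j,r_j)$ where $1+e(u_j)\le1/r_j$ has $\mu_j$-measure at most $Cr_j^{2-\alpha_j}$, which tends to $0$. Since $M-\varepsilon\ge\varepsilon$, we get
$$H_{\alpha_j}(u_j)\ge\frac\varepsilon2\log\frac1{r_j}$$
for large $j$. By (14), condition (15) holds. Let $\omega$, $S$ and $\mu_\infty$ be given by Case II of Proposition 6.1.

For annuli centred at $y_j$ we have
$$\mu_j(A(r_j,4R_j))\le\varepsilon+o(1),\qquad\mu_j(A(R_j,2R_j))\to0.$$
So Lemma 4.2 applies with $a=Lr_j$ and $b=R_j$, for any fixed $L\ge4$. Its error term tends to $0$ by (15). Thus
$$\limsup_j\mu_j(A(Lr_j,R_j))\le C\mu_\infty(\{L/2\le|z|\le L\}).$$
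The right side tends to $0$ as $L\to\infty$. Therefore
$$M=\mu_\infty(\mathbb C)=E(\omega)+\sum_{z\in S}M_z.$$

Each $M_z$ is at most $M-\varepsilon$. Otherwise the disc $D(\psi_j(z),r_j/2)$, which lies in $D(z_j,R_j)$ for large $j$, would contradict the minimality of $r_j$. Each $M_z$ is itself a concentrated mass, so the lemma follows by induction on $\lceil M/\varepsilon\rceil$. ∎

**Proof of Theorem B.** By (14) and Case I of Proposition 6.1, there is a harmonic map $u:\Sigma\to X$ with
$$W=E(u)+\sum_{z\in S}M_z.$$
Apply Lemma 7.1 to each $M_z$ and discard the constant spheres. This gives the identity.

Suppose that $W=0$. Then $S$ is empty and $u_j$ converges uniformly to a constant. Lemma 3.1(a) with $\varphi\equiv1$ shows that $u_j$ is constant for large $j$. So $W_\alpha=|\Sigma|$ for some $\alpha>1$.

Since $(1+e)^\alpha\ge1+e^\alpha$, there are sweepouts $\sigma\in\Pi$ with $\sup_p\int e(\sigma_p)^\alpha$ arbitrarily small. By Morrey's inequality, we can choose $\sigma$ so that all slices have image of diameter less than $r_0$. Fix $z_0\in\Sigma$. The homotopy $m_t(\sigma_p(z),\sigma_p(z_0))$ shows that $\Pi$ is trivial. ∎

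**Proof of Theorem A.** By Proposition 2.1, $X$ is semiconvex. Let $\Sigma=S^2$, let $P$ be the closed unit ball in $\mathbb R^{k-2}$, and let $P_0=\partial P$. For $k=2$, $P$ is a point and $P_0$ is empty. The quotient map
$$P\times S^2\to S^k,\qquad(p,z)\mapsto\big(p,\sqrt{1-|p|^2}\,z\big),$$
identifies sweepouts and their homotopies with maps $S^k\to X$ and their homotopies. A sweepout with constant slices corresponds to a map that factors through $P$, and such a map is null-homotopic. So an essential map $S^k\to X$ defines a non-trivial class. By Theorem B, at least one of the spheres $u,\omega_1,\dots,\omega_n$ is non-constant.

In the locally CAT(κ) case, harmonic maps are locally Lipschitz [B2], and their Hopf differential is holomorphic [B1, Lemma 3.7]. A holomorphic quadratic differential on $S^2$ vanishes, so the map is weakly conformal. ∎

## 8. Proof of Theorem C

The example is a cusp with cross-section $S^k$, wound infinitely often around a circle.

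Let $\mathcal H$ be the Hilbert sum of copies of $\mathbb R^{k+1}$ indexed by $n\in\mathbb Z$. Fix a round $k$-sphere of diameter $1$ through the origin of $\mathbb R^{k+1}$, and let $S_n$ be its copy in the $n$-th summand. Put
$$B_t=\bigcup_{n\le t}\exp(n-t)\,S_n,\qquad Y=\{(t,y):t\in\mathbb R,\ y\in B_t\}\subset\mathbb R\times\mathcal H,$$
and give $Y$ the induced metric.

The set $Y\cap\{0\le t\le1\}$ is closed and totally bounded, hence compact. The isometry that increases $t$ by $1$ and shifts the summands by one step preserves $Y$. It generates a free $\mathbb Z$-action. Let $X=Y/\mathbb Z$. Then $X$ is compact, and $Y\to X$ is a locally isometric covering.

We use the jointly Lipschitz map
$$\Phi:[0,\infty)\times Y\to Y,\qquad\Phi_s(t,y)=(t+s,\exp(-s)\,y).$$
It pushes any compact subset of $Y$ into the slice $\{t_1\}\times B_{t_1}$, where $t_1$ is the maximum of $t$ on that subset.

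**Quasiconvexity.** Each $B_t$ is a bouquet of round spheres in mutually orthogonal subspaces, so it is quasiconvex with a universal constant. Two points of $Y$ at distance $r$ can be pushed into a common slice along paths of length at most $Cr$. Hence $Y$ and $X$ are quasiconvex.

**The isoperimetric inequality.** Short loops in $X$ lift to $Y$. It therefore suffices to extend every $L$-Lipschitz loop $f:S^1\to Y$ to a $CL$-Lipschitz map of the disc. Pushing $f$ into a slice is a $CL$-Lipschitz homotopy, so we may assume that $f$ lies in some $B_t$.

We use the following fact [LS]. An $L$-Lipschitz map from a closed subset of $\mathbb R^2$ to a round $k$-sphere, $k\ge2$, has a $CL$-Lipschitz extension to $\mathbb R^2$. By scaling, $C$ does not depend on the radius of the sphere.

If $f$ omits $0$, it lies in a single sphere and this fact applies. Otherwise, extend $f$ by $0$ on all radii that end in $f^{-1}(0)$. This extension is $CL$-Lipschitz. The boundary of each remaining sector is mapped into a single sphere, and we extend over the sectors separately. A segment joining different sectors crosses a radius on which the map is $0$, so the result is $CL$-Lipschitz.

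**Vanishing of $\pi_2$.** Push a given map $f:S^2\to Y$ into some $B_t$. Let $f_n$ be its components. The open sets $U_n=\{f_n\ne0\}$ are pairwise disjoint.

Every map to $S^k$ from a closed subset of a compact metric space of dimension at most $k$ extends to the whole space [HW, Theorem VI.4]. We apply this to $S^2\times[0,1]$, which has dimension $3\le k$. It shows that each $f_n$ is homotopic to $0$ in $\exp(n-t)S_n$, through maps vanishing outside $U_n$.

The diameters of these spheres tend to $0$ as $n\to-\infty$. So the sum of the homotopies converges uniformly to a null-homotopy of $f$ in $B_t$. Thus $\pi_2(X)=\pi_2(Y)=0$.

**Non-vanishing of $\pi_k$.** Let $y_0$ denote the component of $y$ in the summand $n=0$. The map $(t,y)\mapsto(0,\exp(t)\,y_0)$ retracts $Y$ onto $\{0\}\times S_0$. Hence $\pi_k(X)=\pi_k(Y)\ne0$.

**Absence of harmonic spheres.** Lift a harmonic map $S^2\to X$ to $u=(t,y):S^2\to Y$. Its energy density is $|\nabla t|^2+|\nabla y|^2$. For smooth $\varphi\ge0$ with small support, the maps $\Phi_{\epsilon\varphi}(u)$ with $\epsilon\ge0$ are competitors. Differentiating their energy at $\epsilon=0$ gives
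$$\int\Big(2\nabla t\cdot\nabla\varphi-\nabla|y|^2\cdot\nabla\varphi-2\varphi|\nabla y|^2\Big)\ge0.$$
By a partition of unity, this holds for all smooth $\varphi\ge0$. Taking $\varphi\equiv1$ shows that $y$ is constant. The inequality then says that $t$ is superharmonic on $S^2$, so $t$ is constant too. ∎

## References

[B1] C. Breiner, A. Fraser, L.-H. Huang, C. Mese, P. Sargent, Y. Zhang, *Existence of harmonic maps into CAT(1) spaces*, arXiv:1701.02350.

[B2] C. Breiner, A. Fraser, L.-H. Huang, C. Mese, P. Sargent, Y. Zhang, *Regularity of harmonic maps from polyhedra to CAT(1) spaces*, arXiv:1610.07829.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BL] C. Breiner, S. Lakzian, *Bubble tree convergence for harmonic maps into compact locally CAT(1) spaces*, arXiv:1802.08905.

[CM] T. Colding, W. Minicozzi, *Width and finite extinction time of Ricci flow*, Geom. Topol. 12 (2008).

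[DM] M. Degiovanni, M. Marzocchi, *A critical point theory for nonsmooth functionals*, Ann. Mat. Pura Appl. 167 (1994).

[HKST] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev Spaces on Metric Measure Spaces*, Cambridge, 2015.

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.

[J] J. Jost, *Two-Dimensional Geometric Variational Problems*, Wiley, 1991.

[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[La] T. Lamm, *Energy identity for approximations of harmonic maps from surfaces*, arXiv:0705.4589.

[Li] L. Lin, *Closed geodesics in Alexandrov spaces of curvature bounded from above*, arXiv:0909.4981.

[LS] U. Lang, T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005).

[LW] A. Lytchak, S. Wenger, *Area minimizing discs in metric spaces*, Arch. Ration. Mech. Anal. 223 (2017).

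[MVW] D. Meier, N. Vikman, S. Wenger, *Energy minimizing harmonic 2-spheres in metric spaces*, arXiv:2503.08553.

[P] T. Parker, *Bubble tree convergence for harmonic maps*, J. Differential Geom. 44 (1996).

[St] M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).

[SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).
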